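\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\mathop{\rm avg}\nolimits}
\newcommand{\negl}{O(\lambda^{-\infty})}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\title{\bf Controllability of Wave Equations by Bounded Controls, and Optimal Control Problems with Pointwise Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the exact controllability of the wave equation by bounded interior controls. On every closed surface, and on every closed manifold of constant curvature, the geometric control condition implies that any two states in $C^{1+s}\times C^s$, with $s>0$ arbitrary, can be joined by such a control. On flat tori this is false for $s=0$, and a control depending linearly on the target requires $s\ge (n-1)/2$. The proof rests on an $L^1$ observability inequality, which we derive from a Nikodym maximal estimate for light rays. In dimension $n\ge3$ the geometric control condition alone is not sufficient. On surfaces we also obtain finite codimensional controllability by bounded controls for time dependent potentials, and a maximum principle with nontrivial multipliers for semilinear waves with fixed endpoints and pointwise control constraints.
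\end{abstract}

\noindent{\bf Key Words.} Bounded control, $L^1$ observability, finite codimensional controllability, Nikodym maximal function, Pontryagin type maximum principle.

\smallskip
\noindent{\bf AMS subject classifications.} 93B05, 93B07, 49K20, 35L05, 42B25.

\section{Introduction}

A control problem raises two questions: whether a prescribed target can be reached, and how to reach it at least cost. In infinite dimensions the second question depends on the first. When the endpoint is constrained, the multipliers in Pontryagin's principle may all vanish, unless a certain reachable set is finite codimensional (\cite{Fat,LY}). Liu, L\"u and Zhang \cite{LLZ} identified this hypothesis with a controllability property, reduced it to a G{\aa}rding type inequality for the adjoint system, and verified it for wave equations under the geometric control condition.

In that theory the convex hull of the control set has an interior point in the control space, which for waves is $L^2(\omega)$. This excludes the most basic constraint, the pointwise bound $|u(t,x)|\le1$. To treat it one must know which states can be reached by bounded controls.

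Let $M$ be a closed Riemannian manifold of dimension $n\ge2$, let $\omega\subset M$ be open, and consider
\begin{equation}\label{wave}
y_{tt}-\Delta y=\chi_\omega u\quad\text{in }(0,T)\times M .
\end{equation}
Under the geometric control condition, any two states in $H^1\times L^2$ are joined by an $L^2$ control (\cite{RT,BLR}). In one space dimension, bounded controls can be studied along characteristics (see \cite{GL} for boundary controls). For $n\ge2$ the obstacle is focusing: the wave group loses $(n-1)/2$ derivatives in $L^1$ and in $L^\infty$. The usual route to pointwise bounds, used for instance in \cite{PZ}, goes through the regularity of the controls given by the Hilbert uniqueness method (\cite{DL,EZ}). Together with the fixed time estimates of \cite{SSS}, it gives bounded controls for states in $C^{1+s}\times C^s$ with $s>(n-1)/2$. We know of no better H\"older threshold in the literature, and we shall see that no linear construction of the control can lower it.

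The purpose of this paper is to show that the true threshold is $0$. If $M$ is a surface, or has constant curvature, then under the geometric control condition
\begin{center}
\emph{any two states in $C^{1+s}\times C^s$, $s>0$, are joined by a control in $L^\infty$}
\end{center}
(Theorem \ref{main}). The dual statement is that free waves satisfy
\begin{equation}\label{intro}
\sup_{0\le t\le T}\|(\varphi,\varphi_t)(t)\|_{B^{-s}_{1,1}\times B^{-1-s}_{1,1}}\le C\int_0^T\!\!\int_\omega|\varphi|\,dx\,dt .
\end{equation}
The analogue of \eqref{intro} in $L^q(\R^n)$ with $2n/(n+1)\le q\le2$ is the dual of Sogge's local smoothing estimate. For smaller $q$ the corresponding linear estimate is false, and one has to use the fact that $\varphi$ itself solves the equation. In this respect the result resembles the theorem of Bourgain and Brezis \cite{BB} on bounded solutions of $\operatorname{div}Y=f$.

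The main step is a lower bound for the $L^q$ norm of a wave, $1\le q<2$, in terms of its wave packet square function. We prove it one angular scale at a time, by a good-$\lambda$ inequality. Decoupling \cite{BD} shows that the small wave packets cannot concentrate on a sparse set. A Nikodym maximal estimate for light rays shows that the large packets can be discarded. This estimate is our only geometric hypothesis besides the geometric control condition. On surfaces it is due to Mockenhaupt, Seeger and Sogge \cite{MSS}. In constant curvature it follows from the Euclidean local smoothing theorem, proved in \cite{GWZ} for $n=2$ and in a recent preprint of OpenAI for all $n$ (\cite{OAI}; see the exposition \cite{Wang}). Our results on surfaces do not use that theorem. Some input of this kind is unavoidable: on a flat torus \eqref{intro} implies that Kakeya sets have full Minkowski dimension, and for the metrics of Minicozzi and Sogge \cite{MiS} it fails.

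We then return to the questions of \cite{LLZ}. On surfaces, we prove an $L^1$ G{\aa}rding inequality for H\"older potentials depending on time, and deduce a maximum principle under the constraint $|u|\le1$. We do not treat general domains with boundary, and we do not determine the exact loss on manifolds where the Nikodym estimate fails.

The paper is arranged as follows. Section \ref{s2} collects notation and known facts. Section \ref{s3} states the controllability theorem and reduces it to an estimate for half waves, which is proved in Section \ref{s4}. Section \ref{s5} deals with finite codimensional controllability, and Section \ref{s6} with optimal control. Section \ref{s7} contains three examples showing that the results are sharp. The Nikodym estimate is verified in the Appendix.

\section{Notations, notions and some preliminary results}\label{s2}

Throughout, $M$ is smooth, compact, connected and without boundary. We put $P=\sqrt{-\Delta}$, $Q=(0,T)\times M$ and $Z=(0,T)\times\omega$. A quantity is \emph{negligible}, written $\negl$, if it is $O(\lambda^{-N})$ for every $N$.

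Let $\beta_\lambda=\beta(P/\lambda)$, $\lambda=2,4,\dots$, with $\beta\in C_c^\infty(1/2,2)$, be a Littlewood--Paley decomposition with low frequency part $\beta_1$. The norms of $B^s_{p,\infty}$ and $B^s_{p,1}$ are the supremum and the sum of $\lambda^s\|\beta_\lambda f\|_p$. Set
\[
\X^s_p=B^{1+s}_{p,\infty}\times B^s_{p,\infty},\qquad
|\varphi|_{s,q}=\sup_{0\le t\le T}\|(\varphi,\varphi_t)(t)\|_{B^{-s}_{q,1}\times B^{-1-s}_{q,1}},\qquad |\varphi|_s=|\varphi|_{s,1}.
\]
Thus $\X^s_p\supset W^{1+s,p}\times W^{s,p}$, and $\X^s_\infty=C^{1+s}\times C^s$ for $0<s<1$.

For a state $\by=(f,g)$, write $[\by,\varphi]_t=\langle g,\varphi(t)\rangle-\langle f,\varphi_t(t)\rangle$. This is bounded by $C\|\by\|_{\X^s_p}|\varphi|_{s,q}$ when $1/p+1/q=1$. An \emph{$L^2$ solution} is a solution in $C([0,T];L^2)\cap C^1([0,T];H^{-1})$. If $y$ is a finite energy solution of $y_{tt}-\Delta y+ay=G_1$, with state $\by=(y,y_t)$, and $\varphi$ is an $L^2$ solution of the same equation with right-hand side $G_2$, then
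\begin{equation}\label{green}
[\by(T),\varphi]_T-[\by(0),\varphi]_0=\int_Q(\varphi G_1-yG_2).
\end{equation}

\begin{definition}
The pair $(\omega,T)$ satisfies {\bf (GCC)} if every unit speed geodesic meets $\omega$ at some time in $(0,T)$.
\end{definition}

\begin{definition}
For a function $G$ on $\R\times M$, let
\[
\mathcal N_{\delta,\ell}G(x)=\sup_\gamma\frac1{\ell\delta^n}\int_{-\ell}^{\ell}\int_{d(x',\gamma(t))<\delta}|G(t,x')|\,dx'dt,
\]
where $\gamma$ ranges over the unit speed geodesics with $\gamma(0)=x$. We say that $M$ satisfies {\bf (N)} if there are $r\in[2,\infty)$ and $\ell_0>0$ such that, for every $\eps>0$,
\[
\|\mathcal N_{\delta,\ell}G\|_{L^r(M)}\le C_\eps\delta^{-\eps}\ell^{-1/r}\|G\|_{L^r(\R\times M)},\qquad 0<\delta\le\ell\le\ell_0 .
\]
\end{definition}

\begin{proposition}\label{nik}
Condition {\bf (N)} holds if $n=2$, and also if $M$ has constant sectional curvature.
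\end{proposition}

The proof is given in the Appendix. We shall use the following known results.

\smallskip\noindent{\bf (F1)} (\cite{Sog,Zw}) Pseudodifferential operators of negative order are bounded on $L^q$ for $1\le q\le\infty$. For $m\in C_c^\infty(0,\infty)$, the operators $m(P/\lambda)$ are bounded in $\Psi^0$ and on each $L^q$, are microlocalized at frequency $\lambda$, and map $L^1$ to $L^2$ with norm $O(\lambda^{n/2})$. The map $A\mapsto A(t)=e^{itP}Ae^{-itP}$ is continuous on each class $\Psi^k$, locally uniformly in $t$, and moves wave front sets by the geodesic flow (Egorov's theorem).

\smallskip\noindent{\bf (F2)} (\cite{SSS}) For $1\le p\le\infty$ and bounded $t$, $\|\beta_\lambda e^{itP}\|_{L^p\to L^p}\lesssim\lambda^{(n-1)/2}$.

\smallskip\noindent{\bf (F3)} (\cite{RT,BLR}) Assume {\bf (GCC)}. A free wave that belongs to $L^2(0,T;H^\sigma_{\rm loc}(\omega))$, $\sigma\in\R$, has data in $H^\sigma\times H^{\sigma-1}$. It is zero if it vanishes on $Z$.

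\smallskip\noindent{\bf (F4)} (\cite[Theorem 1.2]{BD}) Let $p_0=2(n+1)/(n-1)$. Suppose that the functions $G_k$ on $\R^{n+1}$ have Fourier supports in the $\delta$-neighbourhoods of boundedly overlapping sectors, of aperture $O(\delta^{1/2})$, of a truncated circular cone. Then $\|\sum G_k\|_{p_0}\le C_\eps\delta^{-\eps}(\sum\|G_k\|_{p_0}^2)^{1/2}$.

\smallskip\noindent{\bf (F5)} (\cite{Cor}) The maximal operator over all planar rectangles with sides $w\ge h$ has norm $O_\eps((w/h)^\eps)$ on $L^r(\R^2)$, $r\ge2$.

\smallskip\noindent{\bf (F6)} (\cite{OAI}, \cite[Theorem 1.1]{Wang}) For $p=2n/(n-1)$ and $\eps>0$, $\|e^{-it|D|}f\|_{L^p([1,2]\times\R^n)}\le C_\eps\|f\|_{W^{\eps,p}(\R^n)}$. We use this only in Proposition \ref{nik}, for $n\ge3$.

\section{Exact controllability by bounded controls}\label{s3}

The main result of the paper is the following. By Proposition \ref{nik}, it applies to all surfaces and to all manifolds of constant curvature.

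\begin{theorem}\label{main}
Assume {\bf (N)} and {\bf (GCC)}. Let $2\le p\le\infty$ and $s>0$. For any $\by_0,\by_1\in\X^s_p$ there is a control $u$ steering \eqref{wave} from $\by_0$ at time $0$ to $\by_1$ at time $T$, with
\[
\|u\|_{L^p(Z)}\le C\big(\|\by_0\|_{\X^s_p}+\|\by_1\|_{\X^s_p}\big).
\]
\end{theorem}

\begin{remark}
By odd reflection, the case $p=\infty$ extends to the Dirichlet problem in a rectangular box. The states should vanish on the boundary, and the unfolded control region should satisfy {\bf (GCC)}.
\end{remark}

Theorem \ref{main} is dual to an observability inequality.

\begin{theorem}\label{obs}
Assume {\bf (N)} and {\bf (GCC)}. Let $1\le q\le2$ and $s>0$. Every $L^2$ solution of $\varphi_{tt}-\Delta\varphi=0$ satisfies $|\varphi|_{s,q}\le C\|\varphi\|_{L^q(Z)}$.
\end{theorem}

Both theorems follow from an estimate in which the whole manifold is observed.

\begin{proposition}\label{key}
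Assume {\bf (N)}. Let $I$ be a bounded open interval, $1\le q\le2$ and $\eps>0$. If $\lambda\ge1$ and the $P$-spectrum of $v$ lies in $[\lambda/4,4\lambda]$, then
\[
\sup_{|t|\le T}\|e^{itP}v\|_{L^q(M)}\le C\lambda^\eps\|e^{itP}v\|_{L^q(I\times M)} .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{obs}]
We may assume $s<1$. Let $\|\varphi\|_*$ be the norm of the initial data in $H^{-n-1}\times H^{-n-2}$. Up to an affine function of $t$, we have $\varphi=e^{itP}v_++e^{-itP}v_-$.

\step1 By {\bf (GCC)} and compactness, we can write $\mathrm{Id}=\sum_jA_j$ with finitely many $A_j\in\Psi^0$, and find intervals $I_j\Subset(0,T)$, such that for $t\in I_j$ the wave front set of $A_j(t)$ lies over a fixed compact subset of $\omega$. Let $k_\lambda(t)$ be the inverse Fourier transform of $\beta(\cdot/\lambda)$, cut off smoothly to a small fixed neighbourhood of $t=0$. Then $\|k_\lambda\|_1\lesssim1$. Convolution in time gives
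\[
k_\lambda*\varphi=\beta_\lambda e^{itP}v_++\negl\|\varphi\|_*\quad\text{in }C^\infty .
\]
Take $\tilde\beta\in C_c^\infty(1/4,4)$ equal to $1$ on the support of $\beta$, and let $v_j=\tilde\beta(P/\lambda)A_j\beta_\lambda v_+$. Then $\sum v_j=\beta_\lambda v_+$ and $e^{itP}v_j=\tilde\beta(P/\lambda)A_j(t)\beta_\lambda e^{itP}v_+$.

By (F1), the operator $\tilde\beta(P/\lambda)A_j(t)$ has norm $O(\lambda^\eps)$ on $L^q$. For $t\in I_j$ it is unchanged, up to a negligible smoothing operator, if we compose it on the right with a suitable cutoff supported in $\omega$. Proposition \ref{key}, applied to $v_j$ and $I_j$, therefore gives
\[
\sup_{|t|\le T}\|\beta_\lambda e^{itP}v_+\|_q\lesssim\lambda^{2\eps}\|\varphi\|_{L^q(Z)}+\negl\|\varphi\|_* .
\]
The same holds for $v_-$, by conjugation. Taking $2\eps<s$ and summing in $\lambda$, we get
\begin{equation}\label{weak}
|\varphi|_{s,q}\lesssim\|\varphi\|_{L^q(Z)}+\|\varphi\|_* .
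\end{equation}

\step2 If the theorem is false, there are solutions with $|\varphi_k|_{s,q}=1$ and $\|\varphi_k\|_{L^q(Z)}\to0$. By compact embedding, a subsequence converges in $\|\cdot\|_*$. The limit is a free wave that vanishes on $Z$, and it is nonzero by \eqref{weak}. This contradicts (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $1/p+1/q=1$. By Theorem \ref{obs}, the functional $\varphi|_Z\mapsto[\by_1,\varphi]_T-[\by_0,\varphi]_0$ is well defined on the restrictions of free $L^2$ solutions, and it is bounded for the norm of $L^q(Z)$. By the Hahn--Banach theorem it is represented by some $u\in L^p(Z)$ with the stated bound. By \eqref{green}, $u$ steers $\by_0$ to $\by_1$.
\end{proof}

\section{An $L^q$ estimate for half waves}\label{s4}

This section proves Proposition \ref{key}. The case $q=2$ is trivial, so we fix $1\le q<2$.

\subsection{Localization}

Given a point of the cosphere bundle, choose coordinates centred at its base point in which the volume form is $dx$, the metric is Euclidean at $0$, and the covector is $e_n$. Write $z=(t,x)$ and $\xi=\xi_n(\eta,1)$. Let $B$ be a small ball about $0$, and let $\chi_0\in C_c^\infty(3B)$ be real and equal to $1$ on $2B$. Put $U(t)=e^{itP}\chi_0$, so that $U(t)^*U(t)=\chi_0^2$. For $|t|\le t_0$ and $|\eta|\le2c$, the Lax parametrix (\cite{Sog,Zw}) gives
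\begin{equation}\label{lax}
U(t)e^{ix\cdot\xi}=e^{i\xi_n\psi(z,\eta)}a(z,\xi)+O(|\xi|^{-\infty}).
\end{equation}
Here $a$ is a symbol of order $0$, and $\psi=x'\cdot\eta+x_n+t\sqrt{1+|\eta|^2}+O(|z|^2)$, with no error term when $t=0$.

If $c$ is small, the following holds in a small neighbourhood of $z=0$. The maps
\[
X_\eta(z)=\big(t,\nabla_\eta\psi(z,\eta),\psi(z,\eta)\big)=(t,y',y_n)
\]
are diffeomorphisms, uniformly smooth together with their inverses, and the lines $y={\rm const}$ are light rays. In the coordinates $X_{\eta_0}$,
\begin{equation}\label{phase}
\psi(z,\eta_0+\zeta)=y_n+y'\cdot\zeta+\Theta(t,y,\zeta),\qquad\Theta=O(|\zeta|^2),
\end{equation}
and the matrix $\partial_t\partial_\zeta^2\Theta$ is close to the identity. We take $B$ and $t_0\ll\ell_0$ so small that the support of $a$, and all the boxes below that meet it, lie in this neighbourhood.

\begin{proposition}\label{local}
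Let $m_0\in C_c^\infty(\{\xi_n>0,\ |\eta|<c\})$ and let $I\subset(-t_0,t_0)$ be an open interval. If $f=m_0(D/\lambda)f_0$, where $f_0$ is supported in $B$ and $\|f_0\|_2\le1$, then for every $\eps>0$
\[
\|f\|_{L^q(\R^n)}\le C_\eps\lambda^\eps\|U(t)f\|_{L^q(I\times M)}+\negl .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{key}, assuming Proposition \ref{local}]
For bounded $\lambda$ the claim is finite dimensional. Let $\lambda$ be large and $\|v\|_2=1$. By a partition of unity, $v=\sum_kA_kv+\negl$. The sum is finite, and each $A_k$ has the form $\chi_0m_0(D/\lambda)\varrho$ in a chart as above, with $\varrho\in C_c^\infty(B)$. We have $e^{itP}A_kv=A_k(t)e^{itP}v$. Since $\lambda^{-\eps}A_k$ is bounded in $\Psi^{-\eps}$, (F1) shows that $A_k(t)$ has norm $O(\lambda^\eps)$ on $L^q$. Hence, for $I\subset(-t_0,t_0)$,
\[
\|v\|_q\lesssim\lambda^{2\eps}\|e^{itP}v\|_{L^q(I\times M)}+\negl .
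\]
The last term is absorbed, because $1\lesssim\lambda^{n/2}\|v\|_q$.

We now translate in time. The constant is uniform, since every subinterval of $(-t_0,t_0)$ of a given length contains one of finitely many fixed intervals. So the norm on $I\times M$ controls $\|e^{itP}v\|_q$ for all $t$ within distance $t_0/2$ of $I$. Finitely many repetitions reach all $|t|\le T$.
\end{proof}

\subsection{Caps and boxes}

We turn to Proposition \ref{local}. Fix a large integer $J$, let $\lambda$ be large, and put
\[
L=\lceil\lambda^{1/(2J^2)}\rceil,\qquad K=L^J\approx\lambda^{1/(2J)},\qquad h=K^2/\lambda .
\]
Multiplicative constants may depend on $J$, but exponents never do. We write $A\lessapprox A'$ if $A\le CL^{C_0}A'+\negl$, where $C_0$ depends only on $n$ and on the exponent $r$ in {\bf (N)}.

Choose $0\le\vartheta\in C_c^\infty(\R^{n-1})$ with $\sum_{k\in\mathbb Z^{n-1}}\vartheta(\cdot-k)=1$. A \emph{cap} of width $\alpha_\tau=L^{-i}$ is a sequence $\tau=(k_1,\dots,k_i)$ such that
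\[
p_\tau(\eta)=\prod_{l\le i}\vartheta(L^l\eta-k_l)
\]
is not identically zero on $|\eta|\le c$. Fix a point $\eta_\tau$ in its support. We use only widths $\alpha_\tau\ge K^{2-J}\approx K^2\lambda^{-1/2}$. Write $\theta\prec\tau$ if the sequence $\theta$ extends $\tau$. Then $p_\theta=p_\tau p_{\theta|\tau}$, where $p_{\theta|\tau}$ is the product of the additional factors. Over the $\theta\prec\tau$ of a given width, $\sum p_{\theta|\tau}^2\le1$.

If $I=(t_1,t_2)$, let $\chi(t)=\exp(-1/((t-t_1)(t_2-t)))$ on $I$ and $\chi=0$ elsewhere. Where $\chi\ge\lambda^{-N}$, its logarithmic derivative is $O_N(\log^2\lambda)$. Therefore
\begin{equation}\label{chi}
\chi(t')\le2\chi(t)+\negl\qquad\text{if }|t-t'|\le1/K .
\end{equation}
Put $f_\tau=p_\tau(D)f$, $F=\chi(t)U(t)f$ and $F_\tau=\chi(t)U(t)f_\tau$. We discard the negligible remainder in \eqref{lax}, so these waves have compact support in the chart.

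A \emph{$\theta$-box of size $(\ell,w,h')$} is the preimage under $X_{\eta_\theta}$ of a rectangle with side $\ell$ in $t$, side $w$ in each component of $y'$, and side $h'$ in $y_n$. Dilates $C\Pi$ of a box $\Pi$ are taken in these coordinates, and $\Pi(t)$ is its slice at time $t$. If $\theta$ has width $\alpha$, the \emph{$\theta$-tiles} are the boxes of the lattice tiling of size
\[
L^3\Big(\frac1{\lambda\alpha^2},\frac1{\lambda\alpha},\frac1\lambda\Big).
\]

\begin{lemma}\label{boxes}
{\bf (1)} Suppose that $|\eta_\theta-\eta_\tau|\lesssim\alpha$, $\alpha\ell\lesssim w$ and $\alpha w\lesssim h'\lesssim w/\alpha$. Then each $\theta$-box of size $(\ell,w,h')$ lies in a $\tau$-box of size $(\ell,Cw,Ch')$.

{\bf (2)} Suppose that $\lambda^{-1}\le h'\le\min(w,\ell)$, $w^2\lesssim h'$ and $\ell\ll\ell_0$. Let $\mathcal U$ be a union of boxes of size $(\ell,w,h')$, for arbitrary caps, in each of which a set $Y$ has density at least $\rho$. Then
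\[
|\mathcal U|\lessapprox\rho^{-r}|Y|,\qquad|\mathcal U(t)|\lessapprox\rho^{-r}|Y|/\ell\quad\text{for every }t .
\]
\end{lemma}

\begin{proof}
For $z,z'$ in the box, all $\eta$-derivatives of $\psi(z,\eta)-\psi(z',\eta)$ are $O(\ell+w+h')$. So (1) is Taylor's formula.

For (2), fix $t$. Let $G(t',x)$ be the indicator function of $Y$ at the point $(t+t',x)$, restricted to $|t'|\le\ell$. A box $\Pi$ is a union of light rays together with their $h'$-neighbourhoods. By Fubini's theorem, if $\Pi(t)\ne\emptyset$ the density of $Y$ in $\Pi$ is at most $C\avg_{\Pi(t)}\mathcal N_{Ch',C\ell}G$.

Since $w^2\lesssim h'$, the slice $\Pi(t)$ lies in a Euclidean parallelepiped of comparable volume, with edges $Cw(e_k-\nu_ke_n)$, $k<n$, and $Ch'e_n$, where $|\nu_k|\le1$. The average over it is dominated by a composition of $n-1$ of the maximal operators in (F5), acting in the $(x_k,x_n)$-planes. By (F5), {\bf (N)} and Chebyshev's inequality,
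\[
|\mathcal U(t)|\lesssim\lambda^\eps\rho^{-r}\ell^{-1}|Y\cap\{|t'-t|\le\ell\}| .
\]
Take $\eps$ so small that $\lambda^\eps\le L$, and integrate in $t$.
\end{proof}

A multiplier is \emph{adapted to} $\theta$ if it has the form $m_1(\xi_n/\lambda)m_2((\eta-\eta_\theta)/\alpha_\theta)$, with $m_1$ and $m_2$ in bounded subsets of $C_c^\infty(0,\infty)$ and $C_c^\infty(\R^{n-1})$. We always take $m_1=1$ on the range of $\xi_n$ in the support of $m_0$. Let $\tilde m_\theta$ be an adapted multiplier equal to $1$ on the support of $\hat f_\theta$.

\begin{lemma}\label{kernel}
Let $m$ be adapted to a cap $\theta$ of width $\alpha$, and let $\mathcal K=U(t)m(D)U(t')^*$. The kernel of $\mathcal K$ is $O(\lambda^n\alpha^{n-1})$. It is negligible unless the points $X_{\eta_\theta}(z)=(t,y)$ and $X_{\eta_\theta}(z')=(t',\bar y)$ satisfy
\[
d:=\lambda\alpha|y'-\bar y'|+\lambda|y_n-\bar y_n|\lesssim L^3+\lambda\alpha^2|t-t'| .
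\]
Moreover, $\mathcal KU(t')g=U(t)m(D)g+\negl$ if $g$ is $f$ or one of the $f_\tau$.
\end{lemma}

\begin{proof}
By \eqref{lax}, the kernel is an integral in $\xi$ with phase $\xi_n(\psi(z,\eta)-\psi(z',\eta))$. In the variables $\varsigma=\xi_n/\lambda$ and $\zeta=(\eta-\eta_\theta)/\alpha$, this phase is
\[
\varsigma\big(\lambda(y_n-\bar y_n)+\lambda\alpha(y'-\bar y')\cdot\zeta+E(\zeta)\big),
\]
where $E=O(\lambda\alpha^2|z-z'|)=O(\lambda\alpha^2|t-t'|+\alpha d)$ in $C^\infty$. Outside the stated region, the gradient of the phase is $\gtrsim d\ge L^3$ and its higher derivatives are $O(d)$. So we may integrate by parts any number of times. The last assertion holds because $g$ is negligible outside $2B$, where $\chi_0=1$.
\end{proof}

\subsection{A weighted estimate}

The next lemma is a form of the refined decoupling inequality of \cite{GIOW}. The weighted formulation is that of \cite{CIW} (see also \cite{CLPY}), and refined decoupling for cones and for variable coefficients is found in \cite{Har,GHLW}. We derive the version that we need from (F4).

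\begin{lemma}\label{weighted}
Let $\tau$ have width $\alpha_\tau\in[K^{3-J},K^{-2}]$, and let $\theta$ range over the caps $\theta\prec\tau$ of width $\alpha_\tau/K$. Suppose that a set $V$ has density at most $\rho$ in every $\theta$-tile. Then
\[
\int_V|F_\tau|^2\lessapprox\rho^{2/(n+1)}\sum_\theta\sum_{\mathsf T\text{ near }V}|\mathsf T|\sup_{\mathsf T}|F_\theta|^2 .
\]
Here a $\theta$-tile $\mathsf T$ is near $V$ if $C_1\mathsf T$ meets $V$, for a constant $C_1=C_1(J)$.
\end{lemma}

\begin{proof}
\step1 Let $\sigma$ be a cap of width $\alpha\in[L\alpha_\tau/K,\alpha_\tau]$, and let $\sigma'\prec\sigma$ range over the caps of width $\alpha/L$. We claim that for each $\sigma$-tile $\mathsf T$,
\begin{equation}\label{dec}
\|F_\sigma\|_{L^{p_0}(\mathsf T)}^{p_0}\lesssim L^{1/J}\Big(\sum_{\sigma'}\|F_{\sigma'}\|^2_{L^{p_0}(2\mathsf T)}\Big)^{p_0/2}+\negl .
\end{equation}
Let $(\bar t,\bar y)$ be the centre of $\mathsf T$. Introduce the variables
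\[
s=\lambda\alpha^2(t-\bar t),\quad v'=\lambda\alpha(y'-\bar y'),\quad v_n=\lambda(y_n-\bar y_n),\quad \xi_n=\lambda\varsigma,\quad\eta=\eta_\sigma+\alpha\zeta .
\]
The tile becomes a cube of side $L^3$. Let $A=\partial_t\partial^2_\zeta\Theta(\bar t,\bar y,0)$. By \eqref{phase}, up to a function of $\xi$ alone, the phase is $\varsigma(v_n+v'\cdot\zeta+\frac s2\langle A\zeta,\zeta\rangle+E)$, where
\[
E=\lambda\big(\Theta(t,y,\alpha\zeta)-\Theta(\bar t,\bar y,\alpha\zeta)\big)-\tfrac s2\langle A\zeta,\zeta\rangle .
\]
We have $\alpha\le L^{-3}$ and $\lambda\alpha^2\ge L^6$. On $2\mathsf T$, the first derivatives of $E$ in $(s,v)$ are $O(\alpha+L^3/(\lambda\alpha^2))=O(L^{-3})$. Those of order $k\ge2$ are $O((\lambda\alpha^2)^{1-k})=O(L^{-3k})$.

Let $\chi_{\mathsf T}$ be a bump function equal to $1$ on $\mathsf T$ and supported in $2\mathsf T$. Then $\chi_{\mathsf T}\chi ae^{i\varsigma E}$ is a bump function at scale $L^3$, and its Fourier transform in $(s,v)$ is negligible outside the ball of radius $L^{-2}$. Hence, up to a negligible error, $\chi_{\mathsf T}F_{\sigma'}$ has Fourier support within $L^{-2}$ of a sector of aperture $O(1/L)$ of the cone $\{\varsigma(\frac12\langle A\zeta,\zeta\rangle,\zeta,1)\}$. These sectors overlap boundedly, and the cone is a uniformly bounded linear image of a circular one. So (F4) gives \eqref{dec}.

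\step2 Let $d_\theta$ be the distance, in the coordinates $X_{\eta_\theta}$, for which the $\theta$-tiles are unit cubes. For a large $N$, put
\[
\mu_\theta(z)=\lambda^{-N}+\sum_{\mathsf T\text{ near }V}(1+d_\theta(z,\mathsf T))^{-n-2}\sup_{\mathsf T}|F_\theta|^2,\qquad\mu_\sigma=\sum_{\theta\prec\sigma}\mu_\theta .
\]
If $\theta\prec\sigma$, a doubled $\sigma$-tile has bounded $d_\theta$-diameter, by Lemma \ref{boxes}(1). So $\mu_\sigma$ and each $\mu_{\sigma'}$ are constant on it up to a bounded factor.

Set $V_\tau=V$. For $\sigma'\prec\sigma$ as in Step 1, let $V_{\sigma'}$ be the union of the doubles of the $\sigma$-tiles that meet $V_\sigma$. H\"older's inequality gives
\[
\Big(\sum a_{\sigma'}^2\Big)^{p_0/2}\le\mu_\sigma^{p_0/2-1}\sum a_{\sigma'}^{p_0}\mu_{\sigma'}^{1-p_0/2}\qquad(a_{\sigma'}\ge0).
\]
Inserting this in \eqref{dec} and summing over tiles, we find
\[
\int_{V_\sigma}|F_\sigma|^{p_0}\mu_\sigma^{1-p_0/2}\lesssim L^{1/J}\sum_{\sigma'}\int_{V_{\sigma'}}|F_{\sigma'}|^{p_0}\mu_{\sigma'}^{1-p_0/2}+\negl .
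\]
We iterate this $J$ times. If $C_1$ is large, $V_\theta$ is covered by tiles near $V$, so that $|F_\theta|^2\le\mu_\theta$ on $V_\theta$. With $\mathcal E$ denoting the double sum in the statement, we get
\[
\int_V|F_\tau|^{p_0}\mu_\tau^{1-p_0/2}\lesssim L\mathcal E+\negl .
\]
The density assumption gives $\int_V\mu_\tau\lesssim\rho\mathcal E+\lambda^{n-N}$. Finally,
\[
\int_V|F_\tau|^2\le\Big(\int_V|F_\tau|^{p_0}\mu_\tau^{1-p_0/2}\Big)^{2/p_0}\Big(\int_V\mu_\tau\Big)^{1-2/p_0},
\]
and $1-2/p_0=2/(n+1)$. Since $\mathcal E\le\lambda^C$ and $N$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Comparison of square functions}

Let $2\le j\le J-2$, and let $\theta$ have width $\alpha=K^{-j}$. Stack the $\theta$-tiles in the $y_n$ direction into \emph{planks} $\Pi$ of size $(L^3/(\lambda\alpha^2),L^3/(\lambda\alpha),h)$. Define
\[
e_\Pi=\frac1{|\Pi|}\sum_{\mathsf T\subset\Pi}|\mathsf T|\sup_{\mathsf T}|F_\theta|^2\ \ge\ \avg_\Pi|F_\theta|^2,\qquad
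S_j^2=\sum_{\alpha_\theta=K^{-j}}\ \sum_{\theta\text{-planks }\Pi}e_\Pi1_\Pi .
\]
The thickness $h$ is the same for all $j$. It makes each step behave like a step for the paraboloid, a device related to those of \cite{PS,GWZ}. It costs a power of $K$ only at the first and last levels. The heart of the proof is that a single step costs no power of $K$.

\begin{lemma}\label{onestep}
For $2\le j\le J-3$, we have $\|S_{j+1}\|_q\lessapprox\|S_j\|_q$.
\end{lemma}

\begin{proof}
Below, $\tau$ has width $\alpha=K^{-j}$ and $\theta$ has width $\alpha/K$. Let $w=L^3K/(\lambda\alpha)$ be the width of a $\theta$-plank. Group the $\tau$-planks side by side into \emph{blocks} $R$ of size $(L^3/(\lambda\alpha^2),w,h)$, and put $E_R=\avg_R|F_\tau|^2$. We have $\alpha w\le h$. So Lemma \ref{boxes}(1) applies to boxes of the size of a block, between $\tau$ and any $\theta\prec\tau$, in both directions. Lemma \ref{boxes}(2) applies to planks, to blocks, and to their bounded dilates.

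\step1 Let $z$ lie in a $\tau$-block $R$. For $\theta\prec\tau$, let $\Pi_\theta$ be the $\theta$-plank containing $z$. We show that
\begin{equation}\label{orth}
\sum_{\theta\prec\tau}e_{\Pi_\theta}\lessapprox\sum_{R'\subset CR}E_{R'} .
\end{equation}
Fix $t$ in the time interval of $R$, and let $\mathsf T\subset\Pi_\theta$ be a tile. Lemma \ref{kernel} with $m=\tilde m_\theta$, together with \eqref{chi}, gives $\sup_{\mathsf T}|F_\theta|\lessapprox\avg_{(C\mathsf T)(t)}|F_\theta|$. Squaring and averaging over $\mathsf T$,
\[
e_{\Pi_\theta}\lessapprox\avg_{(C\Pi_\theta)(t)}|F_\theta|^2\lesssim\avg_{(C'R)(t)}|F_\theta|^2 .
\]
Next let $m_\theta=m_1(\xi_n/\lambda)p_{\theta|\tau}(\eta)$, which is adapted to $\theta$. By Lemma \ref{kernel}, on $(C'R)(t)$ we have
\[
F_\theta(t)=U(t)m_\theta(D)U(t)^*\big(1_{(C''R)(t)}F_\tau(t)\big)+\negl .
\]
Since $\sum_\theta|m_\theta|^2\lesssim1$, Plancherel's theorem gives $\sum_\theta e_{\Pi_\theta}\lessapprox\avg_{(C''R)(t)}|F_\tau|^2$. Averaging in $t$ proves \eqref{orth}.

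\step2 We discard the large planks. Let $H_1,H_2\ge1$ be parameters and let $\gamma>0$. Call a $\theta$-plank \emph{high} if $S_{j+1}>H_1\gamma$ on more than half of it. Let $Y$ be the union of the $C_2$-dilates of the high planks. By Lemma \ref{boxes}(2),
\begin{equation}\label{high}
|Y|\lessapprox|\{S_{j+1}>H_1\gamma\}| .
\end{equation}
From the definition of a high plank we also have
\begin{equation}\label{low}
\sum_{\Pi\text{ not high}}e_\Pi|\Pi|\le2\int_{\{S_{j+1}\le H_1\gamma\}}S_{j+1}^2 .
\end{equation}
Call a $\tau$-block $R$ \emph{free} if no tile of a high $\theta$-plank, with $\theta\prec\tau$, is near $R$ in the sense of Lemma \ref{weighted}. By Lemma \ref{boxes}(1), $CR$ fits in a bounded dilate of any $\theta$-plank that has a tile near it. So if $C_2$ is large and $z\notin Y$, all the blocks in \eqref{orth} are free. Thus
\begin{equation}\label{free}
S_{j+1}^2\lessapprox\sum_\tau\sum_{R\text{ free}}E_R1_{CR}\qquad\text{outside }Y .
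\end{equation}

\step3 Call a $\tau$-plank $\Pi\subset R$ a \emph{peak} if $\avg_\Pi|F_\tau|^2>H_2E_R$. The peaks fill at most a fraction $1/H_2$ of $R$. We divide the free blocks into three classes.

Class 1 consists of the free blocks in which the peaks carry more than half of $\int_R|F_\tau|^2$. Let $V_\tau$ be the union of the peaks of all free $\tau$-blocks. We estimate its density in a $\theta$-tile $\mathsf T$, where $\theta\prec\tau$, using the coordinates $X_{\eta_\tau}$.

A slice $\mathsf T(t)$ meets boundedly many blocks. The values of $y'$ on their peaks form a set of measure $O(w^{n-1}/H_2)$. Each line $y'={\rm const}$ meets $\mathsf T(t)$ in a set of length $O(L^3/\lambda)$, because $\partial_{y_n}\psi(\cdot,\eta_\theta)\approx1$ by \eqref{phase}. Since $|\mathsf T(t)|\approx w^{n-1}L^3/\lambda$, the density of $V_\tau$ in $\mathsf T$ is $O(1/H_2)$.

No tile near $V_\tau$ belongs to a high plank. So Lemma \ref{weighted} and \eqref{low} give
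\begin{equation}\label{c1}
\sum_{\text{class 1}}E_R|R|\le2\sum_\tau\int_{V_\tau}|F_\tau|^2\lessapprox H_2^{-2/(n+1)}\int_{\{S_{j+1}\le H_1\gamma\}}S_{j+1}^2 .
\end{equation}

Class 2 consists of the other free blocks in which $\{S_j>\gamma\}$ has density at least $1/(8H_2)$. By Lemma \ref{boxes}(2),
\begin{equation}\label{c2}
\Big|\bigcup_{\text{class 2}}CR\Big|\lessapprox H_2^r|\{S_j>\gamma\}| .
\end{equation}

Let $R$ be a remaining free block, that is, a block of class 3. The planks with $E_R/4\le\avg_\Pi|F_\tau|^2\le H_2E_R$ carry at least a quarter of $\int_R|F_\tau|^2$. So they fill at least a fraction $1/(4H_2)$ of $R$. They satisfy $e_\Pi\ge E_R/4$, and $S_j\le\gamma$ on at least half of their union. Therefore
\begin{equation}\label{c3}
\sum_{\text{class 3}}E_R|R|\lesssim H_2\int_{\{S_j\le\gamma\}}S_j^2 .
\end{equation}

\step4 Let $\gamma\ge\lambda^{-N}$. We remove the sets in \eqref{high} and \eqref{c2}, and apply Chebyshev's inequality to \eqref{free}, using \eqref{c1} and \eqref{c3}. This gives
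\begin{align*}
|\{S_{j+1}>\gamma\}|\lessapprox{}&|\{S_{j+1}>H_1\gamma\}|+H_2^r|\{S_j>\gamma\}|\\
&+\frac{H_2}{\gamma^2}\int_{\{S_j\le\gamma\}}S_j^2+\frac{H_2^{-2/(n+1)}}{\gamma^2}\int_{\{S_{j+1}\le H_1\gamma\}}S_{j+1}^2,
\end{align*}
where the implicit exponent $C_0$ does not depend on $H_1$ or $H_2$. We multiply by $\gamma^{q-1}$ and integrate, using
\begin{equation}\label{layer}
\int_0^\infty\gamma^{q-3}\int_{\{S\le H\gamma\}}S^2\,dz\,d\gamma=\frac{H^{2-q}}{2-q}\|S\|_q^q .
\end{equation}
The supports are bounded, so the range $\gamma<\lambda^{-N}$ contributes $O(\lambda^{-N})$. We obtain
\[
\|S_{j+1}\|_q^q\le CL^{C_0}\Big(\big(H_1^{-1}+H_1H_2^{-2/(n+1)}\big)\|S_{j+1}\|_q^q+H_2^r\|S_j\|_q^q\Big)+O(\lambda^{-N}).
\]
Take $H_1=L^{C_0+1}$ and $H_2=H_1^{n+1}$. For large $\lambda$, the first term on the right is absorbed by the left-hand side. Since $N$ is arbitrary, the proof is complete.
\end{proof}

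\begin{proof}[Proof of Proposition \ref{local}]
\step1 The planks of level $j=2$ have diameter $O(K^5/\lambda)$. Apply Lemma \ref{kernel} with $m=m_1(\xi_n/\lambda)p_\tau(\eta)$ and $g=f$, and use \eqref{chi}. This gives
\[
S_2(t,x)\lesssim K^C\lambda^n\int_{|x-x'|\lesssim K^5/\lambda}|F(t,x')|\,dx'+\negl .
\]
Hence $\|S_2\|_q\lesssim K^C\|F\|_q+\negl$. Put $S=S_{J-2}$. Since $L^J=K$, repeated use of Lemma \ref{onestep} yields
\begin{equation}\label{SF}
\|S\|_q\lesssim K^C\|F\|_q+\negl .
\end{equation}

\step2 We recover $f$ from $S$. Let $\theta$ have width $K^{2-J}$, and put $w_*=K^2\lambda^{-1/2}$ and $h_*=K^4/\lambda$. Tile the slab $|t|\le t_0$ by $\theta$-boxes $\Gamma$ of size $(2t_0,w_*,h_*)$, keeping those whose slice $\Gamma(0)$ meets $2B$. Let $\Gamma^*$ be a large bounded dilate of $\Gamma$ in the $y$ variables.

By Lemma \ref{kernel} and the $L^2$ boundedness of $\mathcal K$, we have $\int_{\Gamma(0)}|f_\theta|^2\lesssim\int_{\Gamma^*(t)}|U(t)f_\theta|^2+\negl$ for each $t$. Multiplying by $\chi(t)^2$ and integrating,
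\begin{equation}\label{back}
\int_{\Gamma(0)}|f_\theta|^2\lesssim\sum_{\Pi\cap\Gamma^*\ne\emptyset}e_\Pi|\Pi|+\negl ,
\end{equation}
where $\Pi$ ranges over $\theta$-planks. Each of them meets boundedly many $\Gamma^*$, and $|\Pi|\ge K^{-C}|\Gamma|$.

Call $\Gamma$ \emph{heavy} if $\Gamma^*$ meets a $\theta$-plank on more than half of which $S>\gamma$. In that case $\{S>\gamma\}$ has density at least $K^{-C}$ in $2\Gamma^*$. Let $X$ be the union of the slices $\Gamma^*(0)$ of the heavy boxes, over all $\theta$. By Lemma \ref{boxes}(2), $|X|\lesssim K^C|\{S>\gamma\}|+\negl$.

Let $X_\theta$ and $X'_\theta$ be the unions of the slices $\Gamma(0)$ of the heavy and of the other $\theta$-boxes. Then
\[
f=\sum_\theta\tilde m_\theta(D)(1_{X_\theta}f_\theta)+\sum_\theta\tilde m_\theta(D)(1_{X'_\theta}f_\theta)+\negl .
\]
The first sum is negligible outside $X$. The $\tilde m_\theta$ overlap boundedly, so by \eqref{back} the square of the $L^2$ norm of the second sum is at most $C\int_{\{S\le\gamma\}}S^2+\negl$. For $\gamma\ge\lambda^{-N}$ we conclude that
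\[
|\{|f|>\gamma\}|\lesssim K^C|\{S>\gamma\}|+\gamma^{-2}\int_{\{S\le\gamma\}}S^2+\negl .
\]
Since $f$ is negligible outside $2B$, \eqref{layer} gives $\|f\|_q\lesssim K^C\|S\|_q+\negl$. We combine this with \eqref{SF}. The exponent $C$ does not depend on $J$, and $K\approx\lambda^{1/(2J)}$. Taking $J$ large finishes the proof.
\end{proof}

\section{Finite codimensional controllability by bounded controls}\label{s5}

In this section and the next, $M$ is a surface. Let $0<\kappa<1/2$ and $a\in L^\infty(0,T;C^\kappa(M))$. Consider
\begin{equation}\label{pot}
y_{tt}-\Delta y+a(t,x)y=\chi_\omega u,
\end{equation}
together with the adjoint equation
\begin{equation}\label{adj}
\varphi_{tt}-\Delta\varphi+a(t,x)\varphi=G .
\end{equation}
Let $\mathcal I$ be the space of $L^2$ solutions of \eqref{adj}, with $G=0$, that vanish on $Z$. The following is the counterpart for bounded controls of the result of \cite[Section 6.1]{LLZ}.

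\begin{theorem}\label{codim}
Assume {\bf (GCC)}, and let $0<s<s'<\kappa$.

{\bf (1)} Every $L^2$ solution of \eqref{adj} with $G\in L^\infty(Q)$ satisfies the G{\aa}rding type inequality
\begin{equation}\label{garding}
|\varphi|_s\le C\big(\|\varphi\|_{L^1(Z)}+\|G\|_{L^1(Q)}+|\varphi|_{s'}\big).
\end{equation}
The constant depends on $a$ only through a bound for its norm.

{\bf (2)} The space $\mathcal I$ is finite dimensional. For $\by_0,\by_1\in C^{1+s}\times C^s$, the following assertions are equivalent: a control in $L^\infty(Z)$ steers \eqref{pot} from $\by_0$ to $\by_1$; a control in $L^2(Z)$ does so; $[\by_1,\varphi]_T=[\by_0,\varphi]_0$ for all $\varphi\in\mathcal I$.
\end{theorem}

\begin{proof}
\step1 Let $w$ solve $w_{tt}-\Delta w=G-a\varphi$ with zero initial data. By (F2) with $n=2$,
\[
\|\beta_\lambda w(t)\|_1+\lambda^{-1}\|\beta_\lambda w_t(t)\|_1\lesssim\lambda^{-1/2}\|\beta_\lambda(G-a\varphi)\|_{L^1(Q)} .
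\]
Multiplication by a $C^\kappa$ function is bounded on $B^{-s'}_{1,1}$, and $s'<1/2$. Hence $|w|_s+\|w\|_{L^1(Q)}\lesssim\|G\|_{L^1(Q)}+|\varphi|_{s'}$. Theorem \ref{obs}, applied to $\varphi-w$, gives \eqref{garding}.

By the Arzel\`a--Ascoli theorem, a sequence of solutions that is bounded for $|\cdot|_s$ has a subsequence that converges for $|\cdot|_{s'}$. Together with \eqref{garding}, this shows that $\dim\mathcal I<\infty$.

\step2 Let $\varphi$ solve \eqref{adj} with $G=0$, and suppose only that $|\varphi|_{s'}<\infty$ and that $\varphi=0$ on $Z$. We show that $\varphi\in\mathcal I$. Since $B^{-s'}_{1,1}\subset H^{-1-s'}$, the function $w$ of Step 1 lies in $C([0,T];H^{-s'})$. The free wave $\varphi-w$ equals $-w$ on $Z$. By (F3) it lies in the same space, and so does $\varphi$. Then $a\varphi\in L^\infty(0,T;H^{-s'})$, so that $w$ is an $L^2$ solution. A second use of (F3) shows that $\varphi$ is one too.

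\step3 We claim that, for $G=0$,
\begin{equation}\label{quot}
\inf_{\varphi'\in\mathcal I}|\varphi-\varphi'|_s\le C\|\varphi\|_{L^1(Z)} .
\end{equation}
Otherwise there are solutions $\varphi_k$ at distance $1$ from $\mathcal I$, with $|\varphi_k|_s\le2$ and $\|\varphi_k\|_{L^1(Z)}\to0$. A subsequence converges for $|\cdot|_{s'}$ to some $\varphi$, which lies in $\mathcal I$ by Step 2. Then \eqref{garding} gives $|\varphi_k-\varphi|_s\to0$, a contradiction.

By \eqref{quot} and the Hahn--Banach theorem, the third assertion in (2) implies the first, as in the proof of Theorem \ref{main}. The first implies the second, and the second implies the third by \eqref{green}.
\end{proof}

\section{Applications to optimal control problems with pointwise constraints}\label{s6}

On a surface $M$, consider the semilinear equation
\begin{equation}\label{semi}
y_{tt}-\Delta y+f(y)=b(x)u\quad\text{in }Q,\qquad\by(0)=\by_0 .
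\end{equation}
We make the following hypothesis.

\smallskip\noindent{\bf (A)} The function $f$ is $C^2$ and $f'$ is bounded. The function $b$ is smooth, and $(\{b\ne0\},T)$ satisfies {\bf (GCC)}. The states $\by_0,\by_1$ lie in $C^{1+s}\times C^s$ for some $s\in(0,1/2)$. The functions $f^0$ and $f^0_y$ are continuous on $\overline Q\times\R$, and $f^1$ is convex and continuous on $[-1,1]$.

\smallskip\noindent{\bf (P)} Minimize $\mathcal J(u)=\int_Q\big(f^0(t,x,y)+f^1(u)\big)$ over the controls with $|u|\le1$ a.e.\ and $\by(T)=\by_1$.

\begin{theorem}\label{pmp}
Assume {\bf (A)}, and let $(\bar u,\bar y)$ be an optimal pair for {\bf (P)}. Then there are $\psi^0\le0$ and $\psi$, with $(\psi^0,\psi)\ne(0,0)$ and $|\psi|_\sigma<\infty$ for all $\sigma>0$, such that
\begin{equation}\label{costate}
\psi_{tt}-\Delta\psi+f'(\bar y)\psi=\psi^0f^0_y(t,x,\bar y).
\end{equation}
For a.e.\ $t$, $b\psi(t)$ is a measure, and $\nu=b\psi(t)\,dt$ is a finite measure on $Q$. If $\nu=\nu_a\,dx\,dt+\nu_s$ is its Lebesgue decomposition, then
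\begin{gather}
\nu_a\bar u+\psi^0f^1(\bar u)=\max_{|v|\le1}\big(\nu_av+\psi^0f^1(v)\big)\quad\text{a.e. in }Q,\label{max}\\
\lim_{\eps\to0}\int_Qe^{\eps\Delta}\bar u\,d\nu_s=|\nu_s|(Q).\label{sing}
\end{gather}
\end{theorem}

Condition \eqref{sing} says that $\bar u$ takes the extreme value $\operatorname{sign}\nu_s$, in the sense of local averages, where the singular part is carried.

\begin{proof}
Fix $0<s_0<s_1<\kappa<s$. By (F2) and Gronwall's inequality, the solutions of \eqref{semi} with $|u|\le1$ are bounded in $L^\infty(0,T;C^s)$. If the controls converge weakly, then the solutions converge in $C([0,T];L^2)$, and hence in $L^\infty(0,T;C^\kappa)$.

\step1 The functional
\[
\mathcal J(u)+\|u-\bar u\|_{L^2(Q)}^2+k\|\by(T)-\by_1\|^2_{H^1\times L^2}
\]
is weakly lower semicontinuous on $\{|u|\le1\}$. Let $u_k$ be a minimizer and $y_k$ the corresponding solution. Comparison with $\bar u$ shows that $\by_k(T)\to\by_1$, and then that $u_k\to\bar u$ in $L^2(Q)$.

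Let $\varphi_k$ be the $L^2$ solution of \eqref{adj} with $a=f'(y_k)$, $G=-f^0_y(t,x,y_k)$, and final data defined by
\[
[\mathbf z,\varphi_k]_T=-2k(\by_k(T)-\by_1,\mathbf z)_{H^1\times L^2}\qquad\text{for all }\mathbf z .
\]
Put $\psi_k=\mu_k\varphi_k$, where $\mu_k>0$ is chosen so that
\begin{equation}\label{norm}
\mu_k+\|b\psi_k\|_{L^1(Q)}+|\psi_k|_{s_1}=1 .
\end{equation}
Convex variations and \eqref{green} give, for every measurable $v$ with $|v|\le1$,
\begin{equation}\label{vi}
\int_Q\big(b\psi_k-2\mu_k(u_k-\bar u)\big)(v-u_k)\le\mu_k\int_Q\big(f^1(v)-f^1(u_k)\big).
\end{equation}

\step2 For small $c>0$, the set $\{|b|>c\}$ satisfies {\bf (GCC)}. By \eqref{garding} and \eqref{norm}, $|\psi_k|_{s_0}$ is bounded, for every $s_0\in(0,s_1)$. Along a subsequence, $\mu_k\to\mu$ and $\psi_k\to\psi$ for $|\cdot|_{s_1}$. The limit solves \eqref{costate} with $\psi^0=-\mu$. By Fatou's lemma, $b\psi(t)$ is a measure for a.e.\ $t$, with integrable total variation. Moreover $b\psi_k\to\nu$ weakly$^*$ as measures on $\overline Q$.

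Apply \eqref{green} to $y_k$ and $\psi_k$, and note that $[\by_k(T)-\by_1,\psi_k]_T\le0$. The endpoints are H\"older continuous, and $f(y_k)-f'(y_k)y_k$ converges in $L^\infty(0,T;C^\kappa)$. So we may pass to the limit, and we find
\begin{equation}\label{Lam}
\limsup_k\int_Qb\psi_ku_k\le\Lambda:=[\by_1,\psi]_T-[\by_0,\psi]_0+\int_0^T\!\langle\psi,f(\bar y)-f'(\bar y)\bar y\rangle\,dt-\mu\int_Q\bar yf^0_y .
\end{equation}
Suppose that $(\mu,\psi)=(0,0)$. Then $\Lambda=0$, and \eqref{vi} with $v=\operatorname{sign}(b\psi_k)$ gives $\|b\psi_k\|_{L^1(Q)}\to0$. This contradicts \eqref{norm}. Thus the multiplier is nontrivial.

\step3 Apply $e^{\eps\Delta}$ to the equation of $\bar y$, pair the result with $\psi$, and let $\eps\to0$. This gives
\[
\Lambda=\lim_{\eps\to0}\int_0^T\langle\psi,e^{\eps\Delta}(b\bar u)\rangle\,dt .
\]
By the Gaussian bounds for the heat kernel, the commutator $[e^{\eps\Delta},b]$ has norm $O(\eps^{1/2})$ on $L^\infty$, and norm $O(1)$ from $L^\infty$ to $C^1$. So it tends to zero as an operator from $L^\infty$ to $C^\kappa$. Therefore
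\[
\Lambda=\lim_{\eps\to0}\int_Qe^{\eps\Delta}\bar u\,d\nu=\int_Q\nu_a\bar u+\lim_{\eps\to0}\int_Qe^{\eps\Delta}\bar u\,d\nu_s .
\]
For continuous $v$ with $|v|\le1$, \eqref{vi} and \eqref{Lam} give $\int v\,d\nu-\mu\int f^1(v)\le\Lambda-\mu\int f^1(\bar u)$. We take the supremum over $v$, using Lusin's theorem, and obtain
\[
\int_Q\max_{|v|\le1}\big(\nu_av-\mu f^1(v)\big)+|\nu_s|(Q)\le\int_Q\big(\nu_a\bar u-\mu f^1(\bar u)\big)+\lim_{\eps\to0}\int_Qe^{\eps\Delta}\bar u\,d\nu_s .
\]
Each term on the right is at most the corresponding term on the left. So both are equalities, which are \eqref{max} and \eqref{sing}.
\end{proof}

\section{Three examples}\label{s7}

For $0\le s<1$, let {\bf (R$_s$)} be the property that every state $(0,g)$ with $g\in C^s(M)$ can be reached from rest in \eqref{wave} by a bounded control. We first give a necessary condition for it, by a wave packet argument of the type introduced in \cite{Fef}.

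\begin{lemma}\label{nec}
Assume {\bf (R$_s$)}. Let $\gamma_1,\dots,\gamma_N$ be unit speed geodesics whose initial points are $\delta$-separated, with $\delta$ small. Let $Y$ be the set of $(t,x)\in Z$ such that $d(x,\gamma_j(T-t))<C\delta$ for some $j$. Then $N\delta^n\lesssim\delta^{-6s}|Y|$.
\end{lemma}

\begin{proof}
By \eqref{green} and the uniform boundedness principle, $|\langle g,\varphi(T)\rangle|\lesssim\|g\|_{C^s}\|\varphi\|_{L^1(Z)}$ for all free $L^2$ solutions. Put $\lambda=\delta^{-3}$. Let $v$ be a sum of disjoint bump functions of height $1$ and radius $\approx\delta$, centred at the points $\gamma_j(0)$. We modulate the $j$-th bump, in a chart, at frequency $\lambda$ in the direction dual to $\dot\gamma_j(0)$. Then $\|v\|_2^2\approx N\delta^n$ and $\|v\|_{C^s}\lesssim\lambda^s$.

By Egorov's theorem for symbols varying at scale $\lambda^{-1/3}$ (\cite{Zw}), the wave $\varphi=e^{-i(T-t)P}v$ is negligible on $Z\setminus Y$. Taking $g=\bar v$ and using the Cauchy--Schwarz inequality, we get $N\delta^n\lesssim\lambda^s(|Y|N\delta^n)^{1/2}+\negl$.
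\end{proof}

In the first two examples, $M=\T^n$ is flat and $\omega$ is disjoint from a ball $B(0,3c)$, with $c<T$.

\subsection{Example 1. The exponent $s=0$ and Kakeya sets}

\begin{proposition}
If {\bf (R$_s$)} holds, then the $\delta$-neighbourhood of any compact Kakeya set $E\subset\R^n$ satisfies $|E_\delta|\gtrsim\delta^{12s}$. In particular, {\bf (R$_0$)} is false.
\end{proposition}

\begin{proof}
Let $A=T/c$. After pigeonholing and an affine change of variables, $E$ contains $\approx\delta^{1-n}$ segments $\{(a_j+\sigma v_j,\sigma):1/(2A)\le\sigma\le2\}$. Here $a_j$ and $v_j$ are bounded, and the $v_j$ are $\delta$-separated. As in \cite{Tao}, apply the map $(x',\sigma)\mapsto(x'/\sigma,1/\sigma)$. It shows that the $C\delta$-neighbourhood $E'$ of the segments $\{(v_j+\sigma a_j,\sigma):1\le\sigma\le A\}$ has measure $O(|E_\delta|)$.

Consider the geodesics that start from the points $(\delta v_j,k\delta^2)$, $0\le k\le1/\delta$, in the directions $(\delta a_j/c,1)$. There are $\approx\delta^{-n}$ of them, and their initial points are $\delta^2$-separated. They stay away from $\omega$ until time $c$. At a time $t'\in[c,T]$, their $C\delta^2$-neighbourhoods lie in the set where $(x'/\delta,t'/c)\in E'$ and $|x_n-t'|\lesssim\delta$. Hence $|Y|\lesssim\delta^n|E_\delta|$. Lemma \ref{nec}, at scale $\delta^2$, gives the inequality. The last claim follows because there are compact Kakeya sets of measure zero.
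\end{proof}

\subsection{Example 2. Linear control operators}

\begin{proposition}
Let $s>0$. Suppose that a bounded linear operator $\mathcal L:C^s(\T^n)\to L^\infty(Z)$ assigns to each $g$ a control steering \eqref{wave} from rest to $(0,g)$. Then $s\ge(n-1)/2$.
\end{proposition}

\begin{proof}
Take a real $\varrho\in C_c^\infty(B(0,c))$, not identically zero. Let $e_k=e^{ik\cdot x}$ and $\varphi_k=\cos((T-t)P)(\varrho\bar e_k)$. By \eqref{green}, $\int\varrho^2=\int_Z\mathcal L(\varrho e_k)\varphi_k$. Multiplying by $\beta(|k|/\lambda)$ and summing over $k\in\mathbb Z^n$, we get
\[
\lambda^n\approx\int_Z(\mathcal L\Phi_z)(z)\,dz,\qquad\Phi_z=\varrho\sum_k\beta(|k|/\lambda)\varphi_k(z)e_k .
\]
Let $W(t,\cdot)$ be the convolution kernel of $\cos(tP)$. For $z=(t,x)$, $\Phi_z$ is a constant multiple of $\varrho\beta_\lambda(\varrho W(T-t,x-\cdot))$. If $x\in\omega$ and $T-t<2c$, it vanishes by finite speed of propagation. For $2c\le T-t\le T$, stationary phase shows that $W(T-t,\cdot)$ is bounded in $B^{-(n+1)/2}_{\infty,\infty}$. Hence $\|\Phi_z\|_{C^s}\lesssim\lambda^{s+(n+1)/2}$.

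The $\Phi_z$ lie in a finite dimensional space, so $|(\mathcal L\Phi_z)(z)|\le\|\mathcal L\|\|\Phi_z\|_{C^s}$ for a.e.\ $z$. Thus $\lambda^n\lesssim\lambda^{s+(n+1)/2}$ for all large $\lambda$.
\end{proof}

\subsection{Example 3. Geometric control is not enough when $n\ge3$}

\begin{proposition}
For each $n\ge3$ there are a smooth metric on $\T^n$ and a pair $(\omega,T)$ satisfying {\bf (GCC)}, for which {\bf (R$_s$)} fails whenever $s<1/6$.
\end{proposition}

\begin{proof}
Following \cite{MiS}, take the cometric $|\xi|^2+2\alpha(x_1)\xi_2\xi_3$. Here $\alpha$ is smooth and periodic, $|\alpha|<1/2$, $\alpha>0$ on $(-1,0)$, and $\alpha=0$ on $[0,1]$. Let $\omega$ be the complement of the closed ball of radius $c$ about $0$, and let $T=3c$. For small $c$, {\bf (GCC)} holds.

On a geodesic with $\xi_3=\dots=\xi_n=0$, the coordinates $x_1$ and $x_2$ move linearly, and $\dot x_3=\alpha(x_1)\xi_2$. From each point $x$ close to $(-c/2,0,\dots,0)$, start such a geodesic with $\xi_1>0$ and $\xi_2/\xi_1=-x_3/\int_{x_1}^0\alpha$. It reaches $\{x_1=x_3=0\}$ well before it enters $\omega$, and then stays in $\{x_3=0\}$ until time $T$. We can therefore apply Lemma \ref{nec} with $N\delta^n\approx1$ and $|Y|\lesssim\delta$. This forces $s\ge1/6$.
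\end{proof}

\section{Appendix}

We prove Proposition \ref{nik}. On surfaces the estimate is that of \cite{MSS}. We include a proof because we need uniformity in $\ell$.

\step1 Split the time integral in $\mathcal N_{\delta,\ell}$ into the part $|t|\lesssim\delta$ and dyadic parts $|t|\approx\ell'$, with $\delta\le\ell'\le\ell$. The first part is bounded by $\delta/\ell$ times an average over a ball of radius $C\delta$, so its norm is $O(\ell^{-1/r})$. Rescale each dyadic part by $\ell'$. Since $\sum_{\ell'}(\ell'/\ell)\ell'^{-1/r}\lesssim\ell^{-1/r}$, it is enough to prove an $O(\delta^{-\eps})$ bound for tubes over $1\le t\le2$. The bound must be uniform over the rescaled metrics. These are close to the Euclidean metric and bounded in $C^\infty$. We may restrict the initial point to a small ball of fixed radius.

\step2 Let $n=2$ and $r=2$. Take $0\le\chi\in C_c^\infty(1/2,3)$ equal to $1$ on $[1,2]$. Using an oriented orthonormal frame, define
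\[
AG(y,\theta)=\int\chi(t)G(t,\exp_y(t\theta))\,dt,\qquad\theta\in S^1 .
\]
Let $\pi_\nu$ be the projection onto the frequencies $k\in[\nu,2\nu)$ in $\theta$. We claim that
\begin{equation}\label{half}
\|\pi_\nu AG\|_{L^2(dy\,d\theta)}\lesssim\nu^{-1/2+\eps}\|G\|_2 .
\end{equation}
Let $g=\pi_\nu g$. Let $\theta(x,y)$ be the direction at $y$ of the geodesic to $x$, and let $\boldsymbol\delta$ be the Dirac mass. For a smooth, compactly supported amplitude $b$,
\[
\|A^*g\|_2^2=\iiint\boldsymbol\delta\big(d(x,y)-d(x,y')\big)\,b(x,y)b(x,y')\,g(y,\theta(x,y))\,\overline{g(y',\theta(x,y'))}\,dx\,dy\,dy' .
\]
Put $\varrho=|y-y'|$. On the region $\varrho\le\nu^{\eps-1}$, bound the product of the two values of $g$ by the sum of their squares. Then integrate the variable that does not occur in the square along a geodesic circle about $x$. The contribution is $O(\nu^{\eps-1}\|g\|_2^2)$.

Now let $\varrho>\nu^{\eps-1}$. The $x$ integral runs along the curve $d(x,y)=d(x,y')$. There the unit vectors $\nabla_xd(x,y)$ and $\nabla_xd(x,y')$ make an angle $\approx\varrho$, and the tangent to the curve bisects this angle. The gradient of $\theta(\cdot,y)$ is a positive smooth multiple of $\nabla_xd(\cdot,y)$ rotated by a right angle. So the derivatives of $\theta(x,y)$ and $\theta(x,y')$ along the curve have opposite signs and size $\approx\varrho$, and their higher derivatives are $O(\varrho)$.

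For $k,k'\in[\nu,2\nu)$, the phase $k\theta(x,y)-k'\theta(x,y')$ therefore has derivative of size $\approx\nu\varrho\ge\nu^\eps$. Integration by parts shows that this region contributes $O(\nu^{-\infty})\|g\|_2^2$. This proves \eqref{half}. Negative frequencies are treated in the same way.

The tube averages of $G\ge0$ are bounded by $CAG_\delta$, where $G_\delta$ is a spatial mollification of $G$ at scale $C\delta$. We have $\|AG_\delta\|_2\lesssim\|G\|_2$ and $\|\partial_\theta AG_\delta\|_2\lesssim\delta^{-1}\|G\|_2$. By Bernstein's inequality in $\theta$ and \eqref{half},
\[
\big\|\sup_\theta|AG_\delta|\big\|_{L^2(dy)}\lesssim\sum_{\nu\text{ dyadic}}\min(\nu^\eps,\nu^{-1/2}\delta^{-1})\|G\|_2\lesssim\delta^{-2\eps}\|G\|_2 .
\]

\step3 Let the metric be Euclidean, with $n\ge3$. Put $p=2n/(n-1)$ and $r=n$, so that $r'=p/2$. By discretization and duality, it suffices to show that
\begin{equation}\label{dual}
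\Big\|\sum_jc_j1_{\mathcal T_j}\Big\|_{p/2}\lesssim\delta^{-\eps}\Big(\delta^n\sum_jc_j^{p/2}\Big)^{2/p}.
\end{equation}
Here $c_j\ge0$, the points $x_j$ are $\delta$-separated, the $e_j$ are unit vectors, and $\mathcal T_j=\{1\le t\le2,\ |x-x_j-te_j|\le2\delta\}$. We may assume that $\delta$ is small.

Let $\phi$ be a Schwartz function with compact Fourier support and $|\phi|\ge1$ on the ball of radius $2$. Put $f_j=\phi((x-x_j)/\delta)e^{i\delta^{-3}x\cdot e_j}$. On the support of $\hat f_j$ we have $|\xi|=e_j\cdot\xi+O(\delta)$. So $|e^{-it|D|}f_j|\ge1/2$ on $\mathcal T_j$. Applying (F6) to $\sum\pm c_j^{1/2}f_j$ and using Khintchine's inequality, we obtain \eqref{dual}.

\step4 Let $M$ have constant curvature, normalized to $1$ or $-1$. In polar coordinates about a point, with radius $\varrho$, define $(t',\varrho')$ by
\[
t'\pm\varrho'=2\tan\frac{t\pm\varrho}2\qquad\text{or}\qquad t'\pm\varrho'=2\tanh\frac{t\pm\varrho}2,
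\]
respectively. This is a local conformal diffeomorphism from $\R\times M$ to Minkowski space, and it preserves $\{t=0\}$. It maps light rays to light rays, and distorts the length and radius of a tube by bounded factors. So {\bf (N)} follows from the Euclidean case. \qed

\end{document}
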